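# Rational isogenies and Serre's uniformity problem for Drinfeld modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q\ge 7$. We prove that for a Drinfeld module of rank two over $\mathbb F_q(\theta)$ without complex multiplication, the image of Galois on the $\mathfrak p$-torsion contains $\mathbf{SL}_2$ for every prime $\mathfrak p$ of degree at least $3$. This bound is optimal. We also complete, for all $q$, the list of rational isogenies of prime degree.

## 1. Introduction, results

Let $\mathbb F_q$ be a finite field of characteristic $p$. We write $A=\mathbb F_q[\theta]$ and $K=\mathbb F_q(\theta)$, we fix a separable closure $K^{\rm sep}$, and we denote by $k$ the algebraic closure of $\mathbb F_q$ in it. A Drinfeld module $\varphi$ of rank two over $K$ is given by
$$\varphi_\theta=\theta+g\tau+\Delta\tau^2,\qquad g\in K,\ \Delta\in K^\times,$$
where $\tau(x)=x^q$. Its invariant is $j=g^{q+1}/\Delta$. It has *complex multiplication* if its endomorphism ring over an algebraic closure of $K$ is larger than $A$.

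Let $\mathfrak p\in A$ be monic and irreducible of degree $d$. The action on the torsion module $\varphi[\mathfrak p]$ gives a representation
$$\rho_{\varphi,\mathfrak p}:\mathrm{Gal}(K^{\rm sep}/K)\to\mathbf{GL}_2(A/\mathfrak p).$$
If $\varphi$ has no complex multiplication, it is surjective for almost all $\mathfrak p$, by Pink and Rütsche [13]. The analogue of Serre's uniformity problem [16] asks for a bound, independent of $\varphi$, on the primes at which the image does not contain $\mathbf{SL}_2$. We find the best such bound.

**Theorem 1.** *Let $q\ge7$. If $\varphi$ has no complex multiplication and $d\geq 3$, then the image of $\rho_{\varphi,\mathfrak p}$ contains $\mathbf{SL}_2(A/\mathfrak p)$.*

The statement fails for every prime of degree $1$ or $2$. Indeed, the modular curve $X_0(\mathfrak p)$ is then a projective line over $K$ (see [7]), while only finitely many $j\in K$ have complex multiplication.

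A *rational $\mathfrak p$-isogeny* of $\varphi$ is a Galois-stable $A/\mathfrak p$-line in $\varphi[\mathfrak p]$. For these we have an analogue of Mazur's theorem [10], with no restriction on $q$.

**Theorem 2.** *Let $d\ge3$. There is a Drinfeld module of rank two over $K$ with a rational $\mathfrak p$-isogeny if and only if $q=3$ and $\mathfrak p=\theta^3-\theta-\epsilon$ with $\epsilon=\pm1$. In that case $j=\epsilon\,\mathfrak p^2(\theta^3-\theta)^4$.*

*Earlier work.* These isogenies have been studied in connection with the conjectures of Poonen [14] and Schweizer [15] on rational torsion points; see also Armana [1]. Pál [11] proved that no rational $\mathfrak p$-isogeny exists when $q=2$ and $d\ge3$, and Ishii [8] proved that none exists when $d=4$. In the proof of Theorem 2 we quote the first result, and the second one for $q=3$ only. Chen and Lee [3] obtained explicit surjectivity bounds that depend on $\varphi$. For elliptic curves over $\mathbb Q$, the split Cartan case of Serre's problem was solved by Bilu and Parent [2], and to our knowledge the non-split case is open.

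*Normalisers of Cartan subgroups.* The main step towards Theorem 1 treats the split and non-split cases together.

**Theorem 3.** *Let $q\ge7$ and $d\ge3$. Suppose that the Galois group preserves a pair of distinct lines of $\varphi[\mathfrak p]\otimes_{A/\mathfrak p}k$. Then one of the following holds:*

1. *$j=0$;*
2. *$j=(\theta^q-\theta)^{q+1}/(c-\theta)^q$ for some $c\in\mathbb F_q$;*
3. *over an algebraic closure of $K$, the module $\varphi$ has an endomorphism of degree one in $\tau$.*

*In each case $\varphi$ has complex multiplication.*

**Corollary 4.** *For $q\ge7$ and $d\ge3$, every $K$-rational point of $X_{\rm sp}^+(\mathfrak p)$ or $X_{\rm ns}^+(\mathfrak p)$ is a cusp or a point with complex multiplication.*

We do not treat Cartan subgroups for $q\le5$.

*A difference equation for Gauss sums.* To a line of $\varphi[\mathfrak p]\otimes_{A/\mathfrak p} k$ we attach Gauss sums in the manner of Thakur [17]. They satisfy the $\tau$-difference equation of Anderson's generating functions (see Pellarin [12]), with the deformation variable specialised at a root of $\mathfrak p$. A stable line, or pair of lines, thus gives algebraic functions of degree at most two over $k(\theta)$ that solve a Riccati equation.

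We count the zeros and poles of $dj/j$, as in the Mason–Stothers inequality [9], and find that $j$ must have many zeros of order less than $q$. The product formula for differences of solutions of the Riccati equation shows that there are few such zeros, unless one of these differences vanishes identically. Such a vanishing forces complex multiplication.

## 2. Gauss sums and their valuations

From now on $q\ge3$ and $d\ge3$. In this section $j\neq0$. Put $F=k(\theta)$, choose a root $\zeta\in k$ of $\mathfrak p$, and write $\zeta_i=\zeta^{q^i}$ for $i\in\mathbb Z$.

We identify $\varphi[\mathfrak p]\otimes_{A/\mathfrak p}k$ with the $\zeta$-eigenspace $V$ of $\varphi_\theta$ in $\varphi[\mathfrak p]\otimes_{\mathbb F_q}k$. We fix a Galois-stable set $\mathcal L$ of $n$ lines of $V$. Either $n=1$ and the line is defined over $A/\mathfrak p$, or $n=2$ and $\mathcal L=\{\ell,\ell^*\}$. Let $F'/F$ be the extension, of degree at most $n$, cut out by the action on $\mathcal L$.

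### 2.1. The functions $y_i$

For $x=\sum_r x_r\otimes \xi_r\in V$, put $G_i(x)=\sum_r\xi_r^{q^i}x_r\in K^{\rm sep}$. This sequence is periodic in $i$. By the Moore determinant, it is identically zero only if $x=0$. The eigenvector condition gives
$$(\zeta_i-\theta)G_i=gG_{i-1}^q+\Delta G_{i-2}^{q^2}.\tag{1}$$

Let $\gamma\in\mathrm{Gal}(K^{\rm sep}/K)$ induce the $q$-th power map on $k$. Then $\gamma G_i(x)=G_{i+1}(\gamma x)$, and $\gamma^2$ fixes each line of $\mathcal L$.

Let $x$ span $\ell\in\mathcal L$. If $G_i(x)=0$, then $G_{i+2}(x)=0$, and (1) makes the whole sequence vanish. So no $G_i(x)$ is zero, and we can define
$$y_i=y_i(\ell)=g\,G_{i-1}^q/G_i,\qquad w_i=(\zeta_i-\theta)/y_i .$$
These depend only on $\ell$ and lie in $F'$. We have $\gamma y_i(\ell)=y_{i+1}(\gamma\ell)$, and $y_{i+d}=y_i$ if $n=1$. Equation (1) becomes
$$w_i=1+y_{i-1}^q/j.\tag{2}$$

For $n=2$ we write $y_i^*=y_i(\ell^*)$ and $s_i=y_i+y_i^*\in F$. By (2),
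$$(\zeta_i-\theta)\,j\,(y_i-y_i^*)=-y_iy_i^*\,(y_{i-1}-y_{i-1}^*)^q.\tag{3}$$
We have $y_i\ne y_i^*$. Otherwise equality holds for all $i$, so $G_i/G_i^*=(G_{i-1}/G_{i-1}^*)^q$. By periodicity $G_i/G_i^*=\xi^{q^i}$ with $\xi\in k$, which gives $x=\xi x^*$.

We use divided differences at distinct nodes $\zeta_i$, such as $y[i,l]=(y_i-y_l)/(\zeta_i-\zeta_l)$. Equation (2), and the Leibniz rule applied to $y_iw_i=\zeta_i-\theta$, give
$$y[i-1,l-1]^q=j\,w[i,l],\qquad y[i-1,l-1,r-1]^q=j\,w[i,l,r],\tag{4}$$
$$y_iw[i,l]+y[i,l]w_l=1,\qquad y_iw[i,l,r]+y[i,l]w[l,r]+y[i,l,r]w_r=0.\tag{5}$$

Suppose that $n=1$ and $\zeta_i\neq\zeta_l$. Then $y_i\neq y_l$, since otherwise $\gamma^{-1}$ and (2) would also give $w_i=w_l$. In the same way, (4) and (5) show that no $y[i,l,r]$ vanishes when $n=1$.

### 2.2. Local behaviour

We normalise each place $v$ of $F$ by $v(F^\times)=\mathbb Z$ and extend it to $K^{\rm sep}$. Valuations on $F'$ then lie in $\frac1n\mathbb Z$. The symbol $\langle\cdot\rangle$ denotes the mean over $\ell\in\mathcal L$ and over a common period in $i$. Put
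$$J=v(j),\qquad a_i=v(y_i),\qquad c_i=v(\zeta_i-\theta),$$
and let $c=0$ for finite $v$, and $c=-1$ for $v=\infty$. Thus $c_i\ge c$. By (2),
$$a_i=c_i\ \text{ if } qa_{i-1}>J,\qquad a_i=c_i+J-qa_{i-1}\ \text{ if }qa_{i-1}<J.\tag{6}$$

If $n=2$ and $v(y_i)=v(y_i^*)$ for all $i$, take mean valuations in (3) and use $v(y_i-y_i^*)\ge a_i$. This gives
$$(q+1)\langle a_i\rangle\le J+\langle c_i\rangle.\tag{7}$$

We call $v$ *good* if $J\ge qc$, and *bad* otherwise. At a bad place we write $e=-J$.

**Lemma 5.** *At a good place, there are numbers $b_i\ge0$, periodic in $i$, such that*
$$a_i=\frac{J+c}{q+1}+qb_{i-1}-b_i.$$

*Proof.* Take $b_i=v(G_i)+(v(\Delta)-c)/(q^2-1)$. Equation (1) and $J\ge qc$ give $q^2b_{i-2}\ge\min(b_i,qb_{i-1})$. So the least $b_i$ is not negative. ∎

**Lemma 6.** *At a bad place, each line of $\mathcal L$ is of one of the following two kinds.*

1. *Small: $a_i=c_i$ and $v(w_i-1)\ge e+qc>0$ for all $i$. Then $v(y_i-y_l)\ge0$.*
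2. *Large: $a_i=-e/q$ for all $i$. Then*
$$v(y_i/y_l-1)\ge\delta_v:=\min\Big(\frac e{q^2},\frac{e/q+c}{q-1}\Big)>0.$$

*If $n=2$, at least one line is large. For a large line at a finite place, we have $v(y[i,l,r])=-e/q+e/q^2+e/q^3$, and therefore $q^3\mid ne$.*

*Proof.* If $qa_{i-1}\ne J$ for some $i$, then $a_i\ge c_i$ by (6). All later terms equal the corresponding $c_i$, and by periodicity all terms do. The remaining assertions in 1 follow from (2). By (7), two lines cannot both be small.

For a large line, $v(w_i)\ge e/q+c>0$. So (2) gives $q\,v(y_{i-1}/y_{l-1}-1)=v(w_i-w_l)$. Let $\delta$ be the least of the numbers $v(y_i/y_l-1)$. From
$$w_i-w_l=(\zeta_i-\zeta_l)/y_i+w_l(y_l/y_i-1)\tag{8}$$
we get $q\delta\ge\min(e/q,\ e/q+c+\delta)$. Hence $\delta\geq\delta_v$.

Now let $v$ be finite. By (5) and (4), $v(w[i,l])=e/q$ and $v(y[i,l])=-e/q+e/q^2$. In the second identity of (5), the middle term has valuation $e/q^2$, and the last term has valuation at least $e/q^2$. Hence $v(w[i,l,r])\ge e/q+e/q^2$. By (4), this gives the stated value as a lower bound for every $v(y[i,l,r])$. The last term therefore has valuation greater than $e/q^2$, and both bounds are equalities. ∎

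A bad place is called *large* if some line is large there, and *small* otherwise. Small places occur only for $n=1$. We put $\delta_v=0$ when $v$ is not large.

A finite place is called *light* if $m=v(j)$ satisfies $0<m<q$ and $p\nmid m$.

**Lemma 7.** *A light place is of one of three types.*

* *Type I: $v\nmid\mathfrak p$, and for each line the $a_i$ are alternately $0$ and $m$.*
* *Type II: $n=2$, $m=(q+1)/2$, and all $a_i$ equal $1/2$.*
* *Type III: $v\mid\mathfrak p$ and $n=1$. If $v$ is the place $\theta=\zeta_0$, then $(a_0,\dots,a_{d-1})$ is $(m+1,0,m,0,\dots,m,0)$ for even $d$, and $(1,0,m,\dots,0,m)$ for odd $d$.*

*Proof.* The equality $qa_{i-1}=m$ is impossible, so (6) always applies.

Suppose that all $a_i$ equal $1/2$ for one line. Then $v$ ramifies in $F'$, so the same holds for the other line, and (6) gives type II.

Otherwise (6) shows that some $a_i$ is at least $1$. From then on the terms are non-negative integers, with $a_i=c_i$ if $a_{i-1}>0$ and $a_i=c_i+m$ if $a_{i-1}=0$. This gives the listed patterns. For $v\mid\mathfrak p$ the pattern does not depend on the line. If $n=2$, (7) would then give $(q+1)((d-1)m/2+1)\le dm+1$, which is false. ∎

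### 2.3. The product formula

Define
$$H=\sum_{v\text{ large}}e+\begin{cases}0&\text{if $\infty$ is large,}\\ q&\text{otherwise,}\end{cases}\qquad C=\sum_{v\text{ small}}(e+qc),$$
$$h=\frac H{q^2},\qquad S=\frac Hq-\frac{H+C}{q+1}=\frac{qh-C}{q+1}.$$
Let $e_\infty\geq q$ be the contribution of $\infty$ to $H$. Then
$$\sum_v\delta_v=h-\lambda,\qquad\text{where}\quad \lambda=\frac{\max(0,\,q^2-e_\infty)}{q^2(q-1)}\le\frac1q.$$
By Lemma 6 there is no finite large place when $h<q/n$. Consequently,
$$\lambda>0\ \text{ and }\ h<q/n\quad\Longrightarrow\quad h<1\ \text{ and }\ \lambda=\frac{1-h}{q-1}.\tag{9}$$

Put $\kappa_v=(J+c)/(q+1)$ at good places, $\kappa_v=-e/q$ at large places, and $\kappa_v=c$ at small places. Since $\sum_vJ=0$, we have $\sum_v\kappa_v=-S$, whichever kind of place $\infty$ is.

The numbers $\nu_v=\langle a_i\rangle-\kappa_v$ are non-negative, and $\nu_v=(q-1)\langle b_i\rangle$ at good places. The product formula for $\prod_{\ell}y_i(\ell)\in F^\times$ gives
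$$\sum_v\nu_v=S.\tag{10}$$

**Proposition 8.** *Let $f_i$ be one of*
$$y_i-y_{i+2}\ \ (t=2),\qquad y[i,i+2,i+4]\ \ (t=3,\ d\ne4),\qquad s_i-s_{i+1}\ \ (t=4,\ n=2),$$
*and suppose that no $f_i$ vanishes, for any line. Put*
$$X_{t,v}=\langle v(f_i)\rangle-\kappa_v-\delta_v+\frac{t\nu_v}{q-1}.$$
*Then $X_{t,v}\ge0$ for all $v$, and*
$$X_t:=\sum_vX_{t,v}=\Big(1+\frac t{q-1}\Big)S-h+\lambda.$$

*Proof.* Each $f_i$ is a $k$-linear combination of $t$ of the functions $y$, and on each line its coefficients have sum zero. At good places, $a_i\ge\kappa_v-b_i$ gives $\langle v(f_i)\rangle\ge\kappa_v-t\langle b_i\rangle$. At bad places, Lemma 6 gives $v(f_i)\ge\kappa_v+\delta_v$. Finally $\sum_v\langle v(f_i)\rangle=0$, and we apply (10). ∎

In particular,
$$X_2\le\frac h{q-1}+\lambda,\qquad X_4\le\frac{3q+1}{q^2-1}\,h+\lambda.\tag{11}$$
By Lemma 7, $X_{2,v}\ge m/2$ in type I, and also in type III when $d$ is even. In type II we have $X_{4,v}\ge1/2$, because $v(s_i-s_{i+1})$ is a positive integer.

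### 2.4. The differential $dj/j$

Put $\Omega=dj/j$ and
$$E=\sum_{v\text{ light}}\Big(1-\frac m{q+1}\Big).$$
We set $v(f\,du)=v(f)$, where $u$ is a uniformiser of $F$ at $v$.

Suppose that a large place $v$ is wildly ramified in $F'$, so that $p=n=2$. Let $\pi$ be a uniformiser of $F'$ at $v$, with conjugate $\pi^*$, and put $\varrho_v=v(\pi^*/\pi-1)\ge1/2$. In all other cases put $\varrho_v=0$. By the formula for the different, at every large place
$$v(df)\ge v(f)-1-\varrho_v\qquad(f\in F').\tag{12}$$
In the wild case we also have $v(f+f^*)\ge v(f)+\varrho_v$. Taking $f=y_i-y_{i+1}$ gives $X_{4,v}\ge\varrho_v$.

**Proposition 9.** *If $\Omega\ne0$, then $S\le E+C+\sum_v\varrho_v$.*

*Proof.* Differentiating (2) gives $dw_i=(1-w_i)\Omega$. Hence
$$\Omega\,\Big(\frac1{w_i}-\frac1{w_l}\Big)=d\log\frac{\zeta_i-\theta}{\zeta_l-\theta}-d\log\frac{y_i}{y_l}.\tag{13}$$

At a finite large place, take a large line and choose $\zeta_i\ne\zeta_l$ with $c_i=c_l=0$. The bracket has valuation $-e/q$. Since $\delta_v\ge1$, the right-hand side has valuation at least $-\varrho_v$. Thus $v(\Omega)\ge e/q-\varrho_v$.

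At infinity, $v(\Omega)\ge e_\infty/q-2-\varrho_\infty$. If $\infty$ is large, this follows from (12) applied to $w_i$. Otherwise it says that $\Omega$ has at most a simple pole.

At a finite small place, $v(\Omega)\ge-1\ge-e$. At a light place, $v(\Omega)=-1$. At every other finite good place, $v(\Omega)\ge-J/(q+1)$.

The sum of $J$ over the finite good places is at most $H+C$. Therefore
$$-2=\sum_vv(\Omega)\ge\frac Hq-2-\sum_v\varrho_v-C-\frac{H+C}{q+1}-E.\qquad∎$$

## 3. Proof of the Theorems

We begin with the two ways in which the inequalities of Section 2 could fail to apply.

**Lemma 10.** *Let $j\neq0$ and $n=2$. If some $y_i-y_{i+2}$ vanishes, alternative 2 of Theorem 3 holds. If some $s_i-s_{i+1}$ vanishes, alternative 3 holds.*

*Proof.* Suppose that $y_i=y_{i+2}$. Applying $\gamma^2$, we find that $y_{i+2r}=y$ is independent of $r$. By (2), so is $w_{i+2r+1}=w=1+y^q/j$. For $l=i$ and $l=i+2$, equation (2) reads
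$$\frac{\zeta_l-\theta}{y}=1+\frac{\zeta_l-\theta^q}{jw^q}.$$
Hence $y=jw^q=\theta^q-\theta$. The element $z=yw$ satisfies $z=y+z^q$, so $z+\theta\in\mathbb F_q$. As $j=y^{q+1}/z^q$, this is alternative 2.

Suppose that $s_i=s_{i+1}$. Applying $\gamma$, we find that $s_i=s$ is independent of $i$. So is $u=w_i+w_i^*=2+s^q/j$, and $uy_iy_i^*=(\zeta_i-\theta)s$. We have $s\ne0$: for odd $p$ by these two identities, and for $p=2$ because $y_i\ne y_i^*$. Thus $u\ne0$.

Put $r=s/u$. Multiplying the equations (2) for the two lines gives
$$\frac{\zeta_i-\theta}r=u-1+\frac{(\zeta_i-\theta^q)r^q}{j^2}.$$
Hence $r^{q+1}=j^2$ and $\theta^q-\theta=r(u-1)$.

Choose $\Delta_1\in\mathbb F_q^\times$ and $g_1$ with $g_1^2=-r\Delta_1$. Then $g_1^{q+1}/\Delta_1=\pm j$. For odd $q$, we fix the sign to be $+$ by choosing the square class of $\Delta_1$. So $\varphi$ is isomorphic to the module $\theta+g_1\tau+\Delta_1\tau^2$. With $\xi=ug_1$, our identities become
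$$\xi+\xi^q=2g_1,\qquad \Delta_1(\theta^q-\theta)=g_1(g_1-\xi).$$
Choose $a$ with $\Delta_1(a^q-a)=g_1-\xi$. Then $g_1(a^q-a)=\theta^q-\theta$ and $\Delta_1(a^{q^2}-a)=g_1^q-g_1$. These equations say that $a+\tau$ is an endomorphism. ∎

For non-constant $f\in F'$, put $\deg f=[F':k(f)]/[F':F]\ge1/n$. Constants have degree $0$. The mean degree of a family $f_i(\ell)$ as in Section 2 is $\sum_v\langle\max(0,-v(f_i))\rangle$. So Lemmas 5 and 6 and equation (10) give, for every $r$,
$$\langle\deg(y_i/y_{i+r})\rangle\le\frac{q+1}{q-1}S\le\frac{qh}{q-1}.\tag{14}$$

**Lemma 11.** *Let $j\neq0$. Suppose either that $n=1$, or that $n=2$, $q\ge7$ and no $s_i-s_{i+1}$ vanishes. Then $\Omega\ne0$.*

*Proof.* Suppose that $\Omega=0$, so that $dw_i=0$. For $\zeta_i\ne\zeta_l$, equation (13) gives
$$d\log(y_i/y_l)=d\log\big((\zeta_i-\theta)/(\zeta_l-\theta)\big),\tag{15}$$
and this differential has no zeros. Hence $y_i/y_l$ is not constant, and $w_i\ne w_l$ by (4). Moreover, (12) gives $\delta_v\le1+\varrho_v$ at large places.

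If $n=1$ or $q$ is odd, all $\varrho_v$ vanish. By Lemma 6 there is then no finite large place, and $h\le1$.

If $n=2$ and $q\ge8$ is even, a finite large place has $\delta_v\ge4$, hence $\delta_v\le\frac43\varrho_v$. So $h-\lambda\le1+\frac43X_4$, and (11) gives $h<3$. Again there is no finite large place. If $h>1$, then $\lambda=0$ and $h\le1+X_4\le1+\frac{25}{63}h$, so $h<5/3$.

In all cases, (14) gives $h\ge(q-1)/(nq)>1/q$. Therefore $\infty$ is large.

Let $n=1$. The degree of $y_i/y_l$ depends only on $l-i$, so it equals $1$ by (14). This function takes the value $1$ at infinity. By (15), it equals $((\zeta_i-\theta)/(\zeta_l-\theta))^{\pm1}$. The sign $+$ would give $w_i=w_l$. So $p=2$ and $y_i=f/(\zeta_i-\theta)$, with $f$ independent of $i$. Then $(w_0-w_1)/(w_0-w_2)$ is constant, while its $q$-th root $(y_{-1}-y_0)/(y_{-1}-y_1)$ is not. This is a contradiction.

Let $n=2$, and consider
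$$R_i=\frac{w_i-w_{i+1}}{w_i-w_{i+2}}=\Big(\frac{y_{i-1}-y_i}{y_{i-1}-y_{i+1}}\Big)^q.$$
Its mean degree is
$$\sum_v\big\langle-\min\big(v(w_i-w_{i+1}),v(w_i-w_{i+2})\big)\big\rangle.$$
By Lemma 5, a finite place contributes at most $\kappa_v+3q\nu_v/(q-1)$. Infinity contributes at most $\kappa_\infty+\nu_\infty+\varepsilon$ with $\varepsilon=1$. If $h>1$, we may take $\varepsilon=0$, by Lemma 6 and (8). Thus
$$\langle\deg R_i\rangle\le\frac{q(2q+1)}{q^2-1}\,h+\varepsilon<\frac q2.$$

A non-constant $q$-th power has degree at least $q/2$, so some $R_i$ is constant. This gives a relation $\sum_{r=i-1}^{i+1}\mu_ry_r=0$ with all $\mu_r\in k^\times$. Substituting $y_r=(\zeta_r-\theta)/w_r$ and differentiating, we obtain
$$\sum_r\mu_r/w_r=\sum_r\mu_r\zeta_r/w_r=0.$$
Hence $w_i/w_{i+1}$ is constant. By Lemma 6 its value at infinity is $1$, which contradicts $w_i\neq w_{i+1}$. ∎

*Proof of Theorem 3.* Alternatives 1 and 3 clearly give complex multiplication. In alternative 2, let $a^{q+1}=c-\theta$. The module with $\varphi_{\theta-c}=(\tau+a)(\tau-a^q)$ has the stated invariant. It is isogenous to $\theta+\tau^2$, as one sees by reversing the two factors.

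Suppose that none of the alternatives holds. We take $n=2$, so that $C=0$. By Lemmas 10 and 11, Proposition 8 applies with $t=2$ and $t=4$, and so does Proposition 9. A place of type I contributes at most $\frac{2q}{q+1}X_{2,v}$ to $E$. The places of type II and the numbers $\varrho_v$ together contribute at most $X_4$. Therefore
$$\frac{qh}{q+1}=S\le E+\sum_v\varrho_v\le\frac{2q}{q+1}X_2+X_4.$$
By (11), this implies
$$(q^2-6q-1)\,h\le(q-1)(3q+1)\,\lambda.$$

As $q\ge7$, we get $\lambda>0$ and $h\le22/7<q/2$. Now (9) and (11) give
$$X_2\le\frac1{q-1}<\frac12,\qquad X_4<\frac3{q-1}\le\frac12.$$
A light place, or a place with $\varrho_v\neq0$, would contribute at least $1/2$ to one of these sums. So $E+\sum_v\varrho_v=0$, which contradicts $S>0$. ∎

For Theorem 2 we compare a module with its quotient. Let $M$ be a rational $\mathfrak p$-isogeny of $\varphi$. Then $M'=\varphi[\mathfrak p]/M$ is a rational $\mathfrak p$-isogeny of $\varphi'=\varphi/M$, and $\varphi'/M'\simeq\varphi$. We mark the quantities attached to $(\varphi',M')$ with a prime.

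**Lemma 12.** *We have $jj'\ne0$, and $v(j')\equiv(-1)^dv(j)\pmod{q+1}$ for every $v$. Moreover,*
$$H'\ge q^dC+q,\qquad H\ge q^dC'+q.$$

*Proof.* Suppose that $g=0$. Since $\gamma$ preserves $M$, no $G_i$ vanishes, and $\eta_i=G_{i-1}^q/G_i$ lies in $F$. By (1), $\Delta\eta_i\eta_{i-1}^q=\zeta_i-\theta$. At the place $\theta=\zeta_0$, the integers $z_i=v(\eta_{i+1}/\eta_i)$ satisfy $z_i+qz_{i-1}=c_{i+1}-c_i$. Hence $(q-1)\max|z_i|\le1$, so all $z_i$ vanish. This contradicts $c_0\ne c_1$. Thus $j\ne0$, and likewise $j'\ne0$.

Write the isogeny with kernel $M$ as $\tau^d+u\tau^{d-1}+\cdots$. Comparing top coefficients gives
$$\Delta'=\Delta^{q^d},\qquad g'=g^{q^d}+u\Delta^{q^{d-1}}-u^{q^2}\Delta^{q^d}.$$
The first formula proves the congruence.

Let $v$ be small for $(\varphi,M)$. Rescale over $K^{\rm sep}$ so that $g=1$ and $v(\Delta)=e$; this does not change the $y_i$. From $qv(G_{i-1})-v(G_i)\ge c$ we get $v(G_i)\ge c/(q-1)$. The elements of $M$ are $k$-linear combinations of the $G_i$, so they satisfy the same bound. Hence $v(u)\ge cq^{d-1}$.

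It follows that $v(g')=0$ and $v(j')=-q^de$. The place $v$ cannot also be small for $(\varphi',M')$, since that would give $e=q^{2d}e$. So it is large for $(\varphi',M')$. Summing over the small places proves the first inequality, and the second follows by symmetry. ∎

*Proof of Theorem 2.* By [11] and [8], we may assume that $q\ge3$ and $(q,d)\ne(3,4)$. Suppose that $\varphi$ has a rational $\mathfrak p$-isogeny. We take $n=1$. Lemma 11 and Proposition 9 give
$$S\le E+C,\qquad\text{that is,}\qquad H\le q(q+1)E+q(q+2)C.\tag{16}$$
The same holds for $\varphi'$.

*Even $d$.* We may assume that $H\ge H'$, so that $C\le h/q^{d-2}$. Let $N$ be the sum of $m$ over the light places. Since $E\le qN/(q+1)$, inequality (16) gives
$$h\le N+\frac{q+2}{q}\,C.\tag{17}$$
It suffices to show that $N=C=0$, which contradicts $h>0$.

Let $q\ge4$. We have $N\le2X_2$, so (11) and (17) give
$$\Big(1-\frac2{q-1}-\frac{q+2}{q^3}\Big)h\le2\lambda.$$
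Hence $\lambda>0$ and $h<10/q<q$. By (9), $h<1$ and $N\le2/(q-1)<1$. So $N=C=0$.

Let $q=3$ and $d\ge6$. At a light place, $v(y_i)\ge m$ for indices of one parity. For indices of the other parity, $v(y_i-(\zeta_i-\theta))\ge2m$ by (2). Hence $\langle v(y[i,i+2,i+4])\rangle\ge3m/2$. Since $\kappa_v=m/4$ and $\nu_v\ge m/4$, we get $X_{3,v}\ge13m/8$. Proposition 8 now gives $N\le(7h+8\lambda)/13$. Together with (17), $C\le h/81$ and $\lambda\le1/3$, this yields $h<1/2$. So again $N=C=0$.

*Odd $d$.* Only the $d$ places above $\mathfrak p$ can be light. By the congruence in Lemma 12, $E+E'\le d$. We first show that $C=C'=0$.

If $C<C'$, then (16) and Lemma 12 give $q^d+q\le q(q+1)E\le dq^2$, which is false. By symmetry $C=C'$. Suppose that $C>0$, and assume, as we may, that $E\le d/2$. Then
$$\big(q^d-q(q+2)\big)C+q\le q(q+1)d/2,$$
which forces $q=d=3$ and $C=C'=1$.

In this case $H,H'\ge30$, so $E,E'\ge5/4$ by (16). As $E,E'\in\{0,3/2,9/4\}$ and $E+E'\le3$, both equal $3/2$. Hence $m=2$ and $H,H'\le33$. The small places of $\varphi$ and $\varphi'$ are finite, since otherwise $H$ or $H'$ would be at least $108$. So $\varphi$ has a finite small place with $e=1$ and a finite large place with $e=27$. Also $e_\infty\in\{3,6\}$, because $q\mid e$ at large places.

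By Lemma 6, each of these two finite places contributes at least $1$ to $X_3$. The places above $\mathfrak p$ contribute at least $3/4$ in total. If $e_\infty=6$, then $\kappa_\infty+\delta_\infty=-3/2$, and infinity contributes at least $1/2$. Thus $X_3\ge11/4$ if $e_\infty=3$, and $X_3\geq 13/4$ if $e_\infty=6$. Proposition 8 gives $X_3=21/8$ and $X_3=11/4$ respectively, a contradiction.

So $C=C'=0$. Now $0<S\le E$, so the places above $\mathfrak p$ are light. By Lemma 7 and (10),
$$\frac{(d-1)m}2+1-\frac{dm}{q+1}=\sum_{v\mid\mathfrak p}\nu_v\le S\le d-\frac{dm}{q+1}.$$
Hence $m\le2$, and likewise $m'\le2$. Since $q+1$ divides $m+m'$, we get $q=3$ and $m=2$. Equality then holds throughout the last display. So $H=6d$, and $\nu_v=0$ for $v\nmid\mathfrak p$.

The places above $\mathfrak p$ contribute at least $d-2$ to $X_2$, while $X_2\le(d+1)/3$ by (11). Thus $d=3$ and $H=18$. The only bad place is then $\infty$, and $\delta_\infty=2$. Away from $\mathfrak p$ the $a_i$ do not depend on $i$. By Lemmas 6 and 7,
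$$y_i=f\cdot(\theta-\zeta_i)(\theta-\zeta_{i+1})^2,$$
with $f$ independent of $i$. Since $\delta_\infty=2$, the element $\epsilon=\zeta_{i+1}-\zeta_i$ is independent of $i$ as well. So $\epsilon=\pm1$ and $\mathfrak p=\theta^3-\theta-\epsilon$.

With $x=\theta-\zeta_i$ we have $x^3=x+\mathfrak p$, and equation (2) becomes
$$-\frac1f-\frac{f^3\mathfrak p^2}{j}\,(x^5+\epsilon x^4)=(x-\epsilon)^2 .$$
Reducing to degree two in $x$ and comparing coefficients gives $f=-\epsilon(\theta^3-\theta)$ and $j=\epsilon\,\mathfrak p^2(\theta^3-\theta)^4$.

Conversely, the curve $Y^2=\epsilon(\theta^3-\theta-\epsilon)$ has no affine point over $\mathbb F_3$, so $A[\sqrt{\epsilon\mathfrak p}]$ has class number one. By the theory of complex multiplication [6], this ring is the endomorphism ring of a Drinfeld module defined over $K$. The kernel of $\sqrt{\epsilon\mathfrak p}$ is a rational $\mathfrak p$-isogeny. ∎

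*Proof of Theorem 1.* Let $G$ be the image of $\rho_{\varphi,\mathfrak p}$ in $\mathbf{PGL}_2(A/\mathfrak p)$. By Theorems 2 and 3, it preserves no point and no pair of points of $\mathbb P^1(k)$. Here we use that a fixed point not defined over $A/\mathfrak p$ has a distinct conjugate, which is also fixed.

By Dickson's classification [4], either $G$ is isomorphic to $\mathfrak A_4$, $\mathfrak S_4$ or $\mathfrak A_5$, or it is conjugate to $\mathbf{PSL}_2(\mathbb F)$ or $\mathbf{PGL}_2(\mathbb F)$ for a subfield $\mathbb F$ of $A/\mathfrak p$. As in Serre [16], we exclude the small groups by means of inertia.

Let $v\mid\mathfrak p$. A twist by an $\mathbb F_q^\times$-valued character does not change the projective representation. So we may use the stable model $(g,\Delta)=(1,1/j)$ if $v(j)\le0$, and $(g,\Delta)=(j^{1/(q+1)},1)$ if $v(j)>0$. It is defined over an extension of $F_v$ of degree $r\le q+1$.

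Let $W\ne0$ be the submodule of points of $\varphi[\mathfrak p]$ of positive valuation. The valuations of its non-zero points are constant on $A/\mathfrak p$-lines, and their sum is $v(\mathfrak p)=1$. There are three cases.

* $W$ is a line. Its non-zero points have valuation $1/(q^d-1)$. On $\varphi[\mathfrak p]/W$, inertia acts trivially if the reduction is good. If the reduction is bad, then $r=1$ and inertia acts through $\mathbb F_q^\times$, by Tate uniformisation [5, §7].
* $W=\varphi[\mathfrak p]$, and all non-zero points have valuation $1/(q^{2d}-1)$. The image of inertia then contains a cyclic group whose order is prime to $p$ and at least $(q^{2d}-1)/r$.
* $W=\varphi[\mathfrak p]$, and two valuations occur. The smaller one is $\mu/(rq^d(q^d-1))$ for an integer $0<\mu<r$. The image of wild inertia then has order at least $q^{d-1}$.

Thus $G$ contains either a cyclic group whose order is prime to $p$ and at least $(q^d-1)/(q+1)>q^{d/2}+1$, or a $p$-group of order at least $q^{d-1}>q^{d/2}$. This rules out $\mathfrak A_4$, $\mathfrak S_4$, $\mathfrak A_5$ and every proper subfield $\mathbb F$. So $G$ contains $\mathbf{PSL}_2(A/\mathfrak p)$, and the commutator subgroup of the image of $\rho_{\varphi,\mathfrak p}$ is $\mathbf{SL}_2(A/\mathfrak p)$. ∎

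*Remark.* The list in Theorem 3 needs some restriction on $q$. For $q=3$, the module of Theorem 2 has its image in the normaliser of a Cartan subgroup at every other prime, and it is not on that list.

## References

[1] C. Armana, Torsion des modules de Drinfeld de rang 2 et formes modulaires de Drinfeld, *Algebra Number Theory* 6 (2012).

[2] Yu. Bilu and P. Parent, Serre's uniformity problem in the split Cartan case, *Ann. of Math.* 173 (2011).

[3] I. Chen and Y. Lee, Explicit surjectivity results for Drinfeld modules of rank 2, *Nagoya Math. J.* 234 (2019).

[4] L. E. Dickson, *Linear Groups with an Exposition of the Galois Field Theory*, Teubner, 1901.

[5] V. G. Drinfeld, Elliptic modules, *Math. USSR-Sb.* 23 (1974).

[6] E.-U. Gekeler, Zur Arithmetik von Drinfeld-Moduln, *Math. Ann.* 262 (1983).

[7] E.-U. Gekeler, *Drinfeld Modular Curves*, Lecture Notes in Math. 1231, Springer, 1986.

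[8] S. Ishii, On isogeny characters of Drinfeld modules of rank two, *Math. Z.* 301 (2022).

[9] R. C. Mason, *Diophantine Equations over Function Fields*, Cambridge Univ. Press, 1984.

[10] B. Mazur, Rational isogenies of prime degree, *Invent. Math.* 44 (1978).

[11] A. Pál, On the torsion of Drinfeld modules of rank two, *J. reine angew. Math.* 640 (2010).

[12] F. Pellarin, Values of certain $L$-series in positive characteristic, *Ann. of Math.* 176 (2012).

[13] R. Pink and E. Rütsche, Adelic openness for Drinfeld modules in generic characteristic, *J. Number Theory* 129 (2009).

[14] B. Poonen, Torsion in rank 1 Drinfeld modules and the uniform boundedness conjecture, *Math. Ann.* 308 (1997).

[15] A. Schweizer, On the uniform boundedness conjecture for Drinfeld modules, *Math. Z.* 244 (2003).

[16] J.-P. Serre, Propriétés galoisiennes des points d'ordre fini des courbes elliptiques, *Invent. Math.* 15 (1972).

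[17] D. S. Thakur, Gauss sums for $\mathbb F_q[T]$, *Invent. Math.* 94 (1988).
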